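# Dilogarithms and the true complexity of systems of cross-ratios

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of Gowers and Wolf with linear forms replaced by cross-ratios over $\mathbb F_p$. We prove an inverse theorem for all such systems: the obstructions to uniformity are finite analogues of the dilogarithm, together with bracket quadratics in discrete logarithms. The dilogarithms cannot be omitted, and some are invisible to every additive and multiplicative Gowers norm. We deduce a criterion of Gowers–Wolf type for control by multiplicative characters.

## 1. Introduction

Gowers and Wolf [GW] asked what kind of uniformity controls an average $\mathbb E_x\prod_{i=1}^t f_i(\psi_i(x))$. For linear forms, the $U^{s+1}$-norm suffices when the powers $\psi_i^{s+1}$ are linearly independent. This was completed by Hatami–Hatami–Lovett [HHL] in $\mathbb F_p^n$, and by Green–Tao [GT] and Altman [Al] in the integers. Manners [Ma] obtained polynomial bounds. By [GTZ], the obstructions in the integers are nilsequences.

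For nonlinear $\psi_i$ over $\mathbb F_p$ there are results on polynomial progressions [Pe, Ku], on the pattern $(x,y,x+y,xy)$ [GS], and on three-term patterns [Ta]. The obstructions there again come from the additive or multiplicative group. The regularity lemma of Chevalier and Levi [CL] covers general algebraic hypergraphs, but concerns definable sets rather than arbitrary functions. We determine the obstructions for a natural class of patterns in which algebraic $K$-theory supplies new ones.

For points $x_i\in\mathbb P^1(\mathbb F_p)$ with lifts $y_i\in\mathbb F_p^2$, put $[ij]=\det(y_i,y_j)$. The cross-ratio satisfies
$$\operatorname{cr}(x_0,x_1,x_2,x_3)=\frac{[03][12]}{[02][13]},\qquad 1-\operatorname{cr}(x_0,x_1,x_2,x_3)=\frac{[01][23]}{[02][13]}.$$
A *system of cross-ratios* is a family $\Psi=(\psi_i)_{i=1}^t$ with $\psi_i=\operatorname{cr}(x_{e_i})$, where the $e_i$ are distinct four-element subsets of $\{0,\dots,D-1\}$, each listed in increasing order. Put
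$$\Lambda_\Psi(f_1,\dots,f_t)=\mathbb E_{x\in\mathbb P^1(\mathbb F_p)^D}\prod_{i=1}^t f_i(\psi_i(x)),$$
with degenerate cross-ratios contributing zero. The five cross-ratios of five points give the pattern in Abel's equation for the dilogarithm:
$$x,\quad y,\quad \frac yx,\quad \frac{1-x^{-1}}{1-y^{-1}},\quad \frac{1-x}{1-y}.\tag{1.1}$$

Let $n=p-1$ and $\mathbb T=\mathbb R/\mathbb Z$. Fix a primitive root $\varpi$, with discrete logarithm $\operatorname{ind}x\in[0,n)$. For labels $\theta=(\theta_{ij})_{0\le i<j\le3}$ in an abelian group, write
$$u(\theta)=\theta_{03}+\theta_{12}-\theta_{02}-\theta_{13},\qquad v(\theta)=\theta_{01}+\theta_{23}-\theta_{02}-\theta_{13}.$$
A *dilogarithm of level* $m\in\mathbb Z/2n\mathbb Z$ is a function $L:\{(r,s)\in\mathbb Z^2:\varpi^r+\varpi^s=1\}\to\mathbb T$ such that
$$L(r+nk,s+nl)=L(r,s)+m\Big(\frac{ks-lr}{2n}+\frac{kl}2\Big),\tag{1.2}$$
$$\sum_{i=0}^4(-1)^iL\big(u(w^{(i)}),v(w^{(i)})\big)=0.\tag{1.3}$$
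In (1.3), $w_{ab}$ are any integers with $\varpi^{w_{ab}}=[ab]$ for five pairwise independent vectors, and $w^{(i)}$ omits the index $i$. These are the monodromy and five-term relations of the Rogers dilogarithm, and $L$ is a character of the extended pre-Bloch group of Neumann and Zickert [Ne, Zi]. For large $p$ there are $2(p^2-1)$ dilogarithms, by Proposition 3.3 and A.4.

A *dilogarithmic phase of rank at most $J$* is a function on $\mathbb F_p\setminus\{0,1\}$ of the form
$$\varphi(x)=L(r,s)+\sum_{j=1}^JQ_{a_j,b_j}(r,s)+\frac{a_0r+b_0s}n,\qquad Q_{a,b}(r,s)=\frac bn\Big(\Big\lfloor\frac{ar}n\Big\rfloor s-\Big\lfloor\frac{as}n\Big\rfloor r\Big).$$
Here $r=\operatorname{ind}x$, $s=\operatorname{ind}(1-x)$, $L$ is a dilogarithm and $a_j,b_j\in\mathbb Z$.

Let $\|f\|_{\rm cr}$ be the box norm of $f\circ\operatorname{cr}$ on $\mathbb P^1(\mathbb F_p)^4$. Its sixteenth power is itself an average over a system of cross-ratios.

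**Theorem 1.1.** *For every $\varepsilon>0$ there are $J$ and $\varepsilon'>0$ such that the following holds for all primes $p\ge5$, all systems $\Psi$ and all $1$-bounded $f_i$. If $|\Lambda_\Psi(f_1,\dots,f_t)|\ge\varepsilon$, then $\|f_i\|_{\rm cr}\ge\varepsilon$ for every $i$. Any $1$-bounded $f$ with $\|f\|_{\rm cr}\ge\varepsilon$ satisfies*
$$\big|\mathbb E_{x\ne0,1}f(x)e(-\varphi(x))\big|\ge\varepsilon'$$
*for some dilogarithmic phase $\varphi$ of rank at most $J$. Conversely, such a correlation implies $\|f\|_{\rm cr}\gg_{J,\varepsilon'}1$.*

Regard $\psi_i$ and $1-\psi_i$ as elements of the free abelian group on the symbols $[ab]$. Their wedge product takes the place of $\psi_i^2$ in the Gowers–Wolf criterion. Say that $\Psi$ is *controlled by characters* if, for $1$-bounded $f_i$ and uniformly in $p$, the average $\Lambda_\Psi$ tends to zero with
$$\min_i\max_{\chi,\chi'}\big|\mathbb E_{x\neq 0,1}f_i(x)\chi(x)\chi'(1-x)\big|,$$
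where $\chi,\chi'$ are multiplicative characters.

**Theorem 1.2.** *If the elements $\psi_i\wedge(1-\psi_i)$ are linearly independent modulo every prime, then $\Psi$ is controlled by characters. If they are dependent modulo some odd prime, then it is not.*

For example, any four of the forms (1.1) are controlled by characters. For all five, even much stronger uniformity is insufficient.

**Theorem 1.3.** *For primes $p\equiv-1\pmod5$ there are explicit sets $E_p\subset\mathbb F_p\setminus\{0,1\}$ containing no configuration (1.1), such that $f=1_{E_p}-\frac15$ has the following properties as $p\to\infty$.*

1. *For each $k$, uniformly over Möbius maps $\gamma$, the $U^k(\mathbb F_p)$-norm and the $U^k(\mathbb F_p^\times)$-norm of $f\circ\gamma$ are $o(1)$.*
2. *The correlation of $f$ with every phase of bounded rank having $L=0$ is $o(1)$.*

Theorems 1.1 and 1.2 are qualitative. The latter does not decide the case of dependence modulo $2$ alone.

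Section 2 uses Furstenberg–Zimmer theory and Mackey groups to reduce to scalar obstructions. Section 3 constructs two cohomological invariants, and Section 4 shows that they classify these obstructions. The combination of Mackey groups with measurable cohomology follows Austin [Au1, Au2], who treats abelian acting groups. The link between dilogarithms and $H^3(\mathrm{SL}_2)$ goes back to Bloch and Wigner. Proposition 3.3 is a finite-field version of results in [Ne, Zi], and is close to [Hu]. The example in Theorem 1.3 uses the cyclic quantum dilogarithm of [CGZ].

### 1.1 Notation, conventions

We write $e(x)=e^{2\pi ix}$. We mostly work with an unbounded nonstandard prime $p$ and with Loeb measures. Characters, subgroups of finite groups and dilogarithms are then internal. Ranks, indices described as finite, and numbers of variables are standard. In almost-everywhere statements we identify internal functions with their standard parts.

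Put $X=\mathbb P^1(\mathbb F_p)$, $V=\mathbb F_p^2\setminus0$, $T=\mathbb F_p^\times$ and $G=\mathrm{SL}_2(\mathbb F_p)$. We identify $X$ with $\mathbb F_p$ up to a null set. On $X^D$ we use the following $\sigma$-algebras.

* $\mathcal A_S$ consists of the sets depending only on $x_S$.
* $\mathcal D_k$ is the join of the $\mathcal A_S$ with $|S|\le k$.
* $\mathcal D_1^+$ is generated by $\mathcal D_1$ and the functions $\chi(x_a-x_b)$.
* $\mathcal B$ is generated by the *invariant characters*, meaning the $\mathrm{PGL}_2$-invariant products $\prod\chi_{ab}(x_a-x_b)$.

On $X^4$ the invariant characters are, up to sign, $\chi(\operatorname{cr})\chi'(1-\operatorname{cr})$. We use freely that $\chi(x-y)$ and $\chi(\det(y,y'))$ have zero box norm when $\chi\neq1$.

For a function $F$ of $k$ variables, $\Box F$ is its alternating product over the $2^k$ vertices of a box. For $\mathbb T$-valued $F$ it is the alternating sum.

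## 2. A structure theorem for invariant functions

This section proves the following proposition.

**Proposition 2.1.**

(a) *A $\mathrm{PGL}_2$-invariant function on $X^D$ which is measurable for $\bigvee_{a,b}\mathcal A_{\{0,a,b\}}$ is $\mathcal B$-measurable. In particular this applies to $\mathcal D_2$-measurable functions.*

(b) *The invariant $\mathcal D_3$-measurable functions on $X^4$ are spanned in $L^2$ by invariant functions $h\eta_0\eta_1\eta_2\eta_3$, where $h\in L^\infty(\mathcal D_2)$ and $\eta_j$ is unimodular and independent of $x_j$.*

Let a group $\Gamma$ act, let $\mathcal I$ be the algebra of invariant sets, and let $\mathcal S$ be a $\sigma$-algebra preserved by $\Gamma$. A *frame over $\mathcal S$* is a measurable map $\xi$ into a compact metrisable group such that $\rho_g=(\xi\circ g)\xi^{-1}$ is $\mathcal S$-measurable for every $g$. The next lemma is the usual Mackey construction.

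**Lemma 2.2.** *Conditionally on $\mathcal S\vee\mathcal I$, a frame $\xi$ is Haar distributed on $\xi M$, for an $\mathcal I$-measurable closed subgroup $M$.*

*Proof.* Let $\nu$ be the conditional law. Then $\nu\circ g=\rho_g\nu$, so $\nu_0=\xi^{-1}\nu$ is invariant. Both $\nu$ and $\nu_0$ are therefore fixed by the conditioning, and $\nu=k\nu_0$ for $\nu$-almost every $k$. Thus $\nu_0$ is supported on its left stabiliser $M$, and is Haar measure on $M$. ∎

Now let $(\Gamma,k)$ be $(\mathrm{Aff},2)$ or $(\mathrm{PGL}_2,3)$. Up to a null set, $\Gamma$ acts simply transitively on $X^k$. For a frame on $X^k$ the subgroup $M$ is therefore constant, and we call it the *group of $\xi$ over $\mathcal S$*. After multiplying on the left by an $\mathcal S$-measurable function, $\xi$ is Haar distributed on this group and independent of $\mathcal S$. We then call it *reduced*.

**Lemma 2.3.** *For $D>k$, every invariant function in $L^2(X^D,\mathcal D_k)$ is a limit of invariant functions, each measurable for $\mathcal D_{k-1}$ and a family $(\xi_S(x_S))_{|S|=k}$ of unitary frames over $\mathcal D_{k-1}$.*

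*Proof.* Apply A.2 to each $\mathcal A_S$ in turn, as A.1 permits. By martingale convergence it suffices to express a vector $w$ on $X^k$ with $w\circ g=\rho_gw$, as in A.2, in terms of a frame.

Let $\rho(g,x)$ be the conditional expectation of $w(gx)w(x)^*$ on the algebra generated by functions of $g$ and $k-1$ of the coordinates. The difference has box norm zero in $x$ for almost every $g$. Hence $\rho(g,\cdot)=\rho_g$ for almost every $g$.

For generic $x_*$, define $\xi(hx_*)=\rho(h,x_*)$. The cocycle identity gives $\xi\circ g=\rho_g\xi$ for almost every $g$. Such $g$ form a subgroup, so this holds for all $g$. Finally $\xi^{-1}w$ is invariant, hence constant. ∎

By double transitivity, a mean-zero function $w$ on $X$ has $\langle w\circ g,w\rangle=0$ for almost every $g\in\mathrm{Aff}$. Let $\Gamma'$ be the group of affine maps whose slope lies in a finite-index subgroup $T'\le T$. Expanding a square shows that
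$$\mathbb E_{g\in\Gamma'}\,\chi(\operatorname{slope}g)\prod_aw_a(gx_a)\quad\text{is almost everywhere constant}\tag{2.1}$$
for all bounded $w_a$ and all $\chi$. In particular, $\Gamma'$-invariant $\mathcal D_1$-measurable functions are constant.

**Lemma 2.4.** *Let $E=\{(x,y):x-y\in T'\}$. Suppose that $\zeta:E\to S^1$ satisfies $\zeta\circ g=\rho_g\zeta$ for all $g\in\Gamma'$, with each $\rho_g$ being $\mathcal D_1$-measurable. Then $\zeta1_E$ is $\mathcal D_1^+$-measurable.*

*Proof.* Since $E$ is independent of $\mathcal D_1$, the $\rho_g$ form a unimodular cocycle on all of $X^2$. The number $\|\rho_g\|_\Box$ is positive for every $g$. It is also a fixed multiple of $\|(\zeta\circ g)\bar\zeta1_E\|_\Box$, the standard part of an internal function of $g$. It is therefore bounded below.

Let $W$ be the element of least norm in the closed convex hull of the functions $\Box\rho_g$. It has positive mean, and uniqueness gives $W=(W\circ g)\Box\rho_g$. By (2.1), $|W|$ is constant, and we normalise it to be $1$. The function
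$$\frac{W(x,x';y,y')\,W(x',x'';y,y'')\,W(x,x'';y',y'')}{W(x,x'';y,y'')\,W(x',x'';y',y'')}$$
is invariant, hence also constant. Fixing generic $x'',y''$ shows that $W$ is a constant times $\Box w$, with $w$ unimodular and $\mathcal D_1$-measurable. After replacing $\zeta$ by $w\zeta$ we have $\Box\rho_g=1$. Thus $\rho_g(x,y)=a_g(x)b_g(y)$.

Choose unimodular $a_g,b_g$ internally in $g$, by minimising the $L^2$ error. Up to infinitesimal error, $a_{gh}=c(g,h)(a_g\circ h)a_h$ with $c$ internal. The coboundary of $c$ is everywhere infinitesimal. It lifts to a real cocycle, so by averaging it is the coboundary of an infinitesimal cochain. All Sylow subgroups of $\Gamma'$ are cyclic, so $H^2(\Gamma',\mathbb T)=0$. We may therefore rescale $a$ and $b$ so that both are cocycles.

Write $a_h$ for the value at the translation by $h$, and put $a(x_*+h)=a_h(x_*)$ for generic $x_*$. Then $a_h(x)=a(x+h)/a(x)$. Define $b$ similarly and divide $\zeta$ by $a(x)b(y)$. Now $a_h=b_h=1$ for all translations. As translations form a normal subgroup, every $a_g$ and $b_g$ is translation invariant, hence constant. So $\zeta$ is a function of $x-y$ and an eigenfunction of $T'$. By Fourier analysis it is a multiple of a character. ∎

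**Lemma 2.5.** *Let $\xi$ be a unitary frame over $\mathcal D_1$ on $X^2$. Its group $K'$ over $\mathcal D_1^+$ has no nontrivial characters.*

*Proof.* Take $\xi$ reduced over $\mathcal D_1$, with group $K\supset K'$. Let $\pi$ be an irreducible representation of $K$ with a $K'$-fixed vector $z\ne0$. Then $\pi(\xi)z$ is $\mathcal D_1^+$-measurable. Decompose it along the orthogonal invariant spaces $\chi(x-y)L^2(\mathcal D_1)$. Each component becomes invariant when multiplied by $\pi(\xi)^{-1}$. Hence
$$\pi(\xi)z'=\chi(x-y)w\tag{2.2}$$
for some $\chi$, some constant $z'\ne0$ and some $\mathcal D_1$-measurable $w$.

The line through $\pi(\xi)z'$ is both $\mathcal D_1$-measurable and independent of $\mathcal D_1$, so it is constant. Thus $\pi$ is one-dimensional. It follows that $K'\supset[K,K]$.

Let $K^\circ$ be the identity component and put $K_1=K^\circ K'$. The characters of the finite group $K/K_1$ satisfy (2.2) with $\chi$ of finite order. Let $T'$ be the common kernel of these $\chi$. On the corresponding set $E$, the coset $\xi K_1$ agrees with a $\mathcal D_1$-measurable function. We may therefore arrange that $\xi\in K_1$ on $E$.

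Let $\pi$ now be a character of $K'$. It is fixed by $K^\circ$, so $K'/\ker\pi$ is central in $K_1/\ker\pi$. The image of $K^\circ$ there is compact, connected and solvable, hence abelian. So $K_1/\ker\pi$ is abelian and $\pi$ extends to $K_1$. By Lemma 2.4, $\pi(\xi)1_E$ is $\mathcal D_1^+$-measurable. Since $\xi$ is conditionally uniform on $\xi K'$, the character $\pi$ is trivial on $K'$. ∎

*Proof of Proposition 2.1.* (a) Fix a generic $x_0$ and move it to $\infty$. This gives an $\mathrm{Aff}$-invariant $\mathcal D_2$-measurable function $F$. By (2.1) it suffices to show that $F$ is $\mathcal D_1^+$-measurable.

We may assume that $F$ is measurable for $\mathcal D_1^+$ and frames $\xi_S$ from Lemma 2.3. Reduce them over $\mathcal D_1^+$, with groups $K'_S$. By A.1 they are jointly Haar distributed given $\mathcal D_1^+$. Let $M\le\prod K'_S$ be given by Lemma 2.2.

We claim that $M$ surjects onto any two factors. One of two distinct pairs has a vertex outside the other. It therefore suffices to show that, if $w(x_1,x_2)$ is bounded and orthogonal to $\mathcal D_1^+$, then
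$$\mathbb E_g\,w(gx_1,gx_2)\,w'(g,x_2,x_3,\dots)=0$$
for every bounded $w'$ not involving $x_1$. Here functions of $x_1$ alone are absorbed into $w$, and characters of differences factor out.

Put $w_y(z)=w(y+z,y)$. After expanding the mean square in $x_1$, the claim follows from
$$\mathbb E_{y,y',\lambda}\big|\mathbb E_zw_y(z)\overline{w_{y'}(\lambda z)}\big|^2=\sum_\chi\big(\mathbb E_y|\widehat{w_y}(\chi)|^2\big)^2\ll\max_\chi\mathbb E_y|\widehat{w_y}(\chi)|^2,$$
whose right side is infinitesimal.

Fix $S$. For each $S'\ne S$, the group $M$ contains elements with arbitrary $S$-coordinate and trivial $S'$-coordinate. Their iterated commutators are supported at $S$. By Lemma 2.5 these generate a dense subgroup of $K'_S$. Hence $M=\prod K_S'$, and
$$F=\mathbb E(F\mid\mathcal D_1^+\vee\mathcal I)=\mathbb E(F\mid\mathcal D_1^+).$$

(b) We may assume that $F=\Phi(x;\xi)$, where $\Phi$ is $\mathcal D_2$-measurable in $x$ and $\xi=(\xi_0,\dots,\xi_3)$ consists of reduced frames on the four faces, with groups $K_j$.

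Any three faces share a vertex. By (a), the conditional expectation of an invariant function on three faces is $\mathcal D_2$-measurable. So the group $M\le\prod K_j$ surjects onto any three factors. Commutators of elements $(k,1,1,*)$ and $(k',1,*,1)$, and their analogues, show that $M\supset\prod[K_j,K_j]$.

Averaging $\Phi$ over the closure of the latter group is an orthogonal projection. It does not change the conditional expectation on $\mathcal D_2\vee\mathcal I$, which is $F$. Comparing norms, it fixes $\Phi$. Thus $F$ lies in the sum of the spaces $\pi(\xi)L^2(\mathcal D_2)$, over characters $\pi$ of $\prod K_j$. These spaces are orthogonal and invariant, so each component of $F$ is invariant. Truncation makes the components bounded. ∎

## 3. Dilogarithms and cocycles

### 3.1 Functions of edge labels

Let $A$ be a compact metrisable abelian group whose finite quotients are cyclic. Vertex labels $\sigma_i\in A$ act on edge labels by $(\theta+\sigma)_{ij}=\theta_{ij}+\sigma_i+\sigma_j$.

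We consider families $(f_S)$ indexed by the $k$-subsets $S$ of $\{0,1,2,3\}$. Each $f_S$ is a measurable $\mathbb T$-valued function of the edge labels in $S$ and of $\sigma^1,\dots,\sigma^j\in A^S$. There are two commuting differentials: the alternating sum $\delta$ over omitted vertices, and the group differential
$$df(\theta;\sigma^1,\dots,\sigma^{j+1})=f(\theta+\sigma^1;\sigma^2,\dots)-f(\theta;\sigma^1+\sigma^2,\dots)+\dots\pm f(\theta;\sigma^1,\dots,\sigma^j).$$

The operator $\delta$ is exact at $k=1,2,3$. Indeed, let $P_i$ substitute fixed generic values for all variables involving the vertex $i$. These commuting projections split the complex into cube complexes, one for each set of vertices on which a function depends. All are exact except the one for the full set.

Call a family *simplicial* if it is a single everywhere-defined function of $k$ ordered vertices. On simplicial functions $\delta$ is exact for all $k\geq1$, by adjoining a first vertex with zero labels.

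Call $R:A^6\to\mathbb T$ *admissible* if $dR=\delta b$ for some $b$. Exactness then gives
$$dR=\delta b,\qquad db=\delta a,\qquad da=\delta c,\qquad dc=0,\tag{3.1}$$
the last after subtracting a constant from $c$. By A.3, each $c_i$ has a class in $H^3(A,\mathbb T)=\operatorname{Sym}^2\widehat A$. The stabiliser of an edge label is $\{(\sigma,-\sigma)\}$, so Shapiro's lemma and $da=\delta c$ show that the four classes agree. Their common value $q(R)$ is additive in $R$, and by exactness it is independent of the choices.

Put $\mu(\theta,\theta')=\theta_{01}(\theta'_{02}-\theta'_{12})+\theta_{02}(\theta'_{12}-\theta'_{01})+\theta_{12}(\theta'_{01}-\theta'_{02})$. This form is antisymmetric, and expansion gives
$$\delta\mu(\theta,\theta')=v(\theta)u(\theta')-u(\theta)v(\theta'),\qquad \mu\big(\theta,(\sigma_i+\sigma_j)_{ij}\big)=\delta\big(\theta_{01}(\sigma_0-\sigma_1)\big).\tag{3.2}$$
On integer labels, $\delta(uv)$ is additive modulo $2$ by (3.2), and it is even on the indicator of each edge. Hence
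$$\tfrac12u(\kappa)v(\kappa)\ \text{ is a simplicial coboundary modulo }1\text{ on integer labels }\kappa.\tag{3.3}$$

Write $\langle\cdot\rangle\in[0,1)$ for the representative of an element of $\mathbb T$. For $\alpha,\beta\in\widehat A$, define integers $k=u(\langle\alpha\theta\rangle)-\langle\alpha u(\theta)\rangle$ and $l=v(\langle\alpha\theta\rangle)-\langle\alpha v(\theta)\rangle$. Set
$$R_{\alpha,\beta}=k\,\beta v(\theta)-l\,\beta u(\theta),\qquad R_\alpha=\tfrac12\big(k\langle\alpha v(\theta)\rangle-l\langle\alpha u(\theta)\rangle+kl\big).$$

**Lemma 3.1.**

(a) *Both functions satisfy (3.1) with simplicial $b,a,c$. Moreover $q(R_{\alpha,\beta})=2\alpha\beta$ and $q(R_\alpha)=\alpha^2$.*

(b) *If $q(R)=0$, then on $(4A)^6$ we have $R=\delta b'+h(u,v)$ for some measurable $b'$ and $h$.*

*Proof.* (a) Let $\kappa_{ij}=\langle\alpha\theta_{ij}\rangle+\langle\alpha\sigma_i\rangle+\langle\alpha\sigma_j\rangle-\langle\alpha(\theta+\sigma)_{ij}\rangle$. Adding $\sigma$ changes $(k,l)$ by $-(u(\kappa),v(\kappa))$. Therefore
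$$dR_{\alpha,\beta}=\delta\mu(\kappa,\beta\theta),\qquad dR_\alpha=\tfrac12\delta\mu(\kappa,\langle\alpha\theta\rangle)+\tfrac12u(\kappa)v(\kappa),\tag{3.4}$$
and both functions are admissible.

We have $d\kappa_{ij}=\gamma_i+\gamma_j$, where $\gamma(\sigma,\sigma')=\langle\alpha\sigma\rangle+\langle\alpha\sigma'\rangle-\langle\alpha(\sigma+\sigma')\rangle$ and subscripts indicate the vertex. By (3.2), for $R_{\alpha,\beta}$ we may take
$$a=(\beta_0-\beta_1)\cup\kappa_{01}-\beta\theta_{01}\cup(\gamma_0-\gamma_1).$$
Then
$$da=-(\beta_0-\beta_1)\cup(\gamma_0+\gamma_1)-(\beta_0+\beta_1)\cup(\gamma_0-\gamma_1)=\delta(2\beta\cup\gamma).$$
This gives the first class. For the second, note that $2R_\alpha=R_{\alpha,\alpha}$. The claim follows for $A=\mathbb T$, where $H^3$ is torsion-free, and then in general by pulling back along $\alpha$.

(b) Write $c=dc'$. Then $a-\delta c'$ is a $2$-cocycle. By Shapiro's lemma and $H^2(A,\mathbb T)=0$, it equals $da'$. So $b-\delta a'$ is a $1$-cocycle.

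On each face the orbit of $0$ contains the open subgroup $(2A)^3$. On this orbit Shapiro's lemma writes the cocycle as $db'$ plus a character of $\sigma$. Thus $e(R-\delta b')$ is an eigenfunction of $(2A)^4$ on $(2A)^6$, and so is a character of $\theta$ times an invariant function. Absorb the character into $\delta b'$. Finally, two points of $(4A)^6$ with the same $(u,v)$ lie in the same $(2A)^4$-orbit. ∎

### 3.2 Invariant cocycles

Let $G$ act on a complex with ordered simplices whose reduced homology vanishes in degrees at most $2$. Let $C^k$ denote its $\mathbb T$-valued cochains. Call a $3$-cochain *exact* if it lies in $\delta C^2$, or equivalently if it vanishes on cycles. The connecting maps of
$$0\to\mathbb T\to C^0\to C^1\to C^2\to\delta C^2\to0$$
give each invariant exact cochain $F$ a *class* in $H^3(G,\mathbb T)$.

The class is natural under equivariant maps. It is zero for coboundaries of invariant cochains, and it restricts to zero on vertex stabilisers. If these stabilisers have $H^2=0$, the long exact sequences also show that
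$$F\text{ has class zero}\ \Longrightarrow\ F=\delta\eta,\quad d\eta=\delta a\quad\text{for some }a\in Z^1(G,C^1).\tag{3.5}$$
In (3.5), $d$ is the differential of $G$.

Fix $T'\le T$ of bounded index, and a coset of $T'$ for each pair $0\le i<j\le3$. Let $Y$ be the clique complex of the following graph. Its vertices form four copies of $V$, called colours. Two vertices of colours $i<j$ are adjacent when their determinant lies in the chosen coset. Let $\bar Y$ be the corresponding complex on four copies of $V/T'$.

On each type of simplex of $\bar Y$, the group $G$ acts as follows. It is transitive on vertices, with stabiliser $\mathbb F_p\rtimes T'$. It is transitive on edges, with stabiliser $T'$. It has at most two orbits on triangles, and these have equal size.

An *octahedron* is a cycle $(y_0-y_0')*\dots*(y_3-y'_3)$ whose vertices lie over distinct points of $X$.

**Lemma 3.2.** *For large $p$, in $Y$ and in $\bar Y$, every bounded reduced cycle of dimension at most $2$ bounds a bounded chain. Every bounded $3$-cycle is a sum of boundedly many octahedra.*

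*Proof.* Consider boundedly many vertices of colours other than $i$. Suppose that they lie over distinct points, or have a common neighbour of colour $i$. By Weil's bound, a proportion $\gg1$ of the vertices of colour $i$ are then adjacent to them all.

We prove the analogous statement, by induction on the number of colours, for the common neighbourhood of a bounded set $P$ of vertices over distinct points. The case of no colours is trivial, as is that of dimension $-1$.

Let $y$ be a vertex of a cycle, with link $Z$. Let $y'$ have the same colour, lie over a different point, and be adjacent to $Z$ and $P$. Replacing $y$ by $y'$ changes the cycle by $\pm(y-y')*Z$. By induction, applied to $P\cup\{y,y'\}$, this is a bounded boundary or, in top dimension, a bounded sum of octahedra.

First use this move to place all vertices over distinct points. Then use it to merge the vertices of each colour in turn. The resulting cycle lies in one simplex, where the assertion is clear. ∎

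Consequently there is a chain contraction $\mathfrak h$ in degrees at most $2$ which sends simplices to bounded chains. The cycles $\tau-\mathfrak h\partial\tau$ are bounded and generate all $3$-cycles. So a cochain vanishing on octahedra is exact.

Let $\alpha_0=\operatorname{ind}/n$ and $R_0=R_{\alpha_0}$. For a dilogarithm $L$ of level $m$, and $w_{ij}=\operatorname{ind}[ij]$, put
$$C_L=L(u(w),v(w))=L(\operatorname{ind}\operatorname{cr},\operatorname{ind}(1-\operatorname{cr}))+mR_0.\tag{3.6}$$
This is a $G$-invariant cocycle on quadruples of pairwise independent vectors.

**Proposition 3.3.** *For large $p$ and each $\mathfrak c\in H^3(G,\mathbb T)$, there is a dilogarithm $L$ such that $C_L$ extends to an invariant cocycle of class $\mathfrak c$ on $V^4$. Its level satisfies $\mathfrak c|_T=\pm m\alpha_0^2$. Every level occurs.*

*Proof.* By A.4, $\mathfrak c$ has a homogeneous representative on $G^4$ whose values have order prime to $p$. Average each variable on the right over the unipotent subgroup. This is an equivariant cochain map fixing constants, so it preserves the class. We obtain an invariant cocycle $C$ on $V^4$.

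Consider the bisimplicial set of arrays $(y_i^j)$ with $y_i^j\in Ty_i^0$. Pull $C$ back to its diagonal by $(y_i^j)\mapsto(y_i^i)$, and apply the Eilenberg–Zilber shuffle map. After adjusting signs, this gives (3.1) for $C$, with simplicial $G$-invariant $b,a,c$ and $[c]=\pm\mathfrak c|_T$. On at most three pairwise independent vectors, a $G$-invariant function is a function of the determinants. So $b,a,c$ are functions of labels, with $A=T$.

Choose $m$ with $[c]=m\alpha_0^2$, and subtract $m$ times the system (3.1) for $R_0$. As in Lemma 3.1(b), we obtain $d(C-mR_0)=\delta b$ with $db=0$.

The group $T^3$ has two orbits on triples of labels, each with stabiliser $\{\pm(1,1,1)\}$. Its $H^1$ is therefore generated by
$$b^{(1)}=\tfrac12(\kappa_{01}+\kappa_{02}+\kappa_{12}),\qquad b^{(2)}=(w_{01}+w_{02}+w_{12})\,b^{(1)},$$
where $\kappa$ is the carry for $\alpha_0$. Direct calculation gives $\delta b^{(1)}=0$ and
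$$\delta b^{(2)}=\tfrac12\big(u(\kappa)v(w)+v(\kappa)u(w)\big)=d(nR_0).$$
After possibly adding $n$ to $m$, and changing $C$ by an invariant coboundary, we have $C=\widetilde L+mR_0$. Here $\widetilde L$ is a $G$-invariant function of four distinct points of $X$.

We must make $\widetilde L$ invariant under an element $g\in\mathrm{GL}_2$ of nonsquare determinant. The calculation (3.4) also shows that $R_0\circ g-R_0$ is the coboundary of an invariant function. So $\Delta=\widetilde L\circ g-\widetilde L$ is a cocycle on the complex of distinct points of $X$, and is exact by A.4. Its class is zero, as we see by pulling back to $Y$ with $T'=T$ and using that $g$ fixes $\mathfrak c$.

Apply (3.5) to $\Delta$. The class of $a$ is a character of $T$. Evaluating $d\eta=\delta a$ at $-1\in G$ shows that this character kills $-1$, so it is divisible by $2$. The map $H^1(G,C^0)\to H^1(G,C^1)$ is multiplication by $\pm2$ on $\widehat T$. Hence $\Delta=\delta h$ with $h$ invariant.

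The two $G$-orbits of triples are exchanged by $g$. After subtracting a constant from $h$, we may write $h=2h'$ with $h'\circ g=-h'$. Then $\widetilde L+\delta h'$ is a function of the cross-ratio.

Extend this function by (1.2) to obtain $L$. It satisfies (1.3) when $w_{ab}=\operatorname{ind}[ab]$. Other choices of $w$ change (3.6) by a coboundary, by (3.2) and (3.3). So $L$ is a dilogarithm.

Finally, by A.4 we may choose $\mathfrak c$ so that $m$ is coprime to $n$. Since $n$ is even, the multiples of $L$ then have every level. ∎

**Lemma 3.4.** *Let $p$ be unbounded, and let $F$ be an internal invariant $3$-cochain on $\bar Y$.*

(a) *If $F$ is infinitesimal on almost every octahedron, then it is almost everywhere infinitesimally close to an invariant exact cochain.*

(b) *If $F$ is exact of class zero, then on $Y$ it is a Borel function of finitely many characters of the determinants.*

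*Proof.* (a) Let $O(\tau,\tau')$ be the octahedron with opposite tetrahedra $\tau,\tau'$. Choose random vertices uniformly subject to the required adjacencies.

Let $Z$ be a bounded cycle over distinct points, in which each tetrahedron has a random vertex. For a further random $\tau'$ we have $Z=\sum_{\tau\in Z}\pm O(\tau,\tau')$. Each octahedron here has at most three fixed vertices, and they span a simplex. Its law modulo $G$ therefore has bounded density. Hence $F(Z)$ is almost surely infinitesimal.

Apply this to $O(\tau,\tau')-O(\tau,\tau'')$. For *every* $\tau$, the value $F(\tau-O(\tau,\tau'))$ concentrates at some $F'(\tau)$. We choose $F'$ internally and invariantly. It is close to $F$ almost everywhere. Given a bounded cycle over distinct points, replace each $\tau$ by $\tau-O(\tau,\tau')$. The same observation shows that $F'$ is infinitesimal on every octahedron, hence on every bounded cycle.

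Let $\epsilon(\tau)$ be the infinitesimal real lift of $F'(\tau-\mathfrak h\partial\tau)$. On bounded cycles, $\epsilon$ is the small lift of $F'$. The same holds for its average $\bar\epsilon$ over $G$. Thus $F'-\bar\epsilon$ is invariant and exact.

(b) Apply (3.5). On each type of edge the class of $a$ is a character of $T'$. On $Y$ this class is represented by $d$ of a function of one vertex which transforms by that character under scaling. So on $Y$ we have $a=da'$, with each $e(a'_{ij})$ an eigenfunction of the $T'$-scalings.

Now $F=\delta(\eta-\delta a')$. Each component of $\eta-\delta a'$ is $G$-invariant, hence a function of three determinants, and its exponential is an eigenfunction of $T'^3$. On each of the at most two orbits it is a character plus a constant. ∎

## 4. Proof of Theorem 1.1

Fix the variables outside $e_i$. Every other form omits a variable of $e_i$, so the Cauchy–Schwarz inequality gives $|\Lambda_\Psi|\le\|f_i\|_{\rm cr}$.

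For bounded $p$ the remaining assertions hold because multiplicative characters span all functions on $\mathbb F_p\setminus\{0,1\}$. By A.1 and compactness, it therefore suffices to prove the following for unbounded $p$.

**Proposition 4.1.** *The invariant $\mathcal D_3$-measurable functions in $L^2(X^4)$ form the closed span of the functions $e(\varphi\circ\operatorname{cr})$, where $\varphi$ ranges over dilogarithmic phases.*

Let $\widehat A$ be a countable group of characters $T\to\mathbb T$ with $\widehat A=\mathbb Z\alpha_0+2\widehat A$. We enlarge it whenever necessary. Let $A$ be its dual and $\iota:T\to A$ the natural map. On $V^D$, the labels $\theta_{ij}=\iota([ij])$ are independent and Haar distributed. Any given $\mathcal B$-measurable function on $X^4$ is a Borel function of $(u(\theta),v(\theta))$.

Let $\alpha=a\alpha_0$ and $\beta=b\alpha_0$. Substituting $\langle aw/n\rangle=aw/n-\lfloor aw/n\rfloor$ into the definition gives
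$$R_{\alpha,\beta}=2abR_0+Q_{a,b}+\delta\mu(\lfloor aw/n\rfloor,\beta\theta).$$
Also $2m'R_0=R_{\alpha_0,m'\alpha_0}$, so nonstandard multiples of $R_0$ are admissible functions on $A^6$. By coning from a fixed vector, $C_L$ is a coboundary off a null set. Hence every phase $\varphi$ satisfies
$$\varphi\circ\operatorname{cr}+R_\varphi=\delta\eta_\varphi,\tag{4.1}$$
for a single function $\eta_\varphi$ of three vectors, where
$$R_\varphi=\Big(m+2\sum_{j\geq 1}a_jb_j\Big)R_0-\sum_{j\geq 1}R_{a_j\alpha_0,b_j\alpha_0}-(a_0\alpha_0)u-(b_0\alpha_0)v.\tag{4.2}$$
These identities hold internally, so we may restrict them to the lifts $(x_i,1)$. In particular $\varphi\circ\operatorname{cr}$ is $\mathcal D_3$-measurable. Since every level occurs, Lemma 3.1(a) shows that the classes $q(R_\varphi)$ exhaust $\operatorname{Sym}^2\widehat A$.

Now fix $\eta=\eta_0\eta_1\eta_2\eta_3$ as in Proposition 2.1(b), and call the invariant elements of $\eta L^\infty(\mathcal D_2)$ *sections*. Assume that there is a nonzero section. A section times the conjugate of another is $\mathcal B$-measurable. So there is a section $\Phi=1_Se(F)$ with $S\in\mathcal B$ maximal, and every section is a $\mathcal B$-measurable multiple of $\Phi$. We regard $S$ as a subset of $A^2$.

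**Lemma 4.2.** *Up to a null set, $S$ contains a coset of $A'^2$ for some open subgroup $A'\le A$.*

*Proof.* We first show that, for almost every box, if fifteen vertices lie in $S$ then so does the sixteenth.

Let $H(x,x')$ be $1_{S^c}(x)$ times the alternating product of $\Phi$ over the other fifteen vertices. Choose the conjugations so that $H\in\eta(x)L^\infty(\mathcal D_2)$, as $\Box\eta=1$ allows. For an invariant character $\chi$ on $X^8$, the function $\mathbb E_{x'}H\chi$ is a section supported off $S$. It is therefore zero.

The function $H(x,x')\overline{H(x,x'')}$ is $\mathcal B$-measurable by Proposition 2.1(a). It is orthogonal to characters involving an edge between $x'$ and $x''$, since these have zero box norm in that edge. Every other invariant character is a product of invariant characters of $(x,x')$ and of $(x,x'')$, as one sees by sending $x_0,x_1,x_2$ to $0,\infty,1$. So the function is orthogonal to these too. Hence $H=0$.

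Let $S^\circ$ be the largest open set contained in $S$ up to a null set. The probability that the other fifteen vertices lie in $S$ is a continuous function of the labels at the first, because translation is continuous in $L^1$. It has positive mean, so $S^\circ\ne\emptyset$.

For any $z,h\in A^2$ there is a labelled box whose vertex $\omega\in\{0,1\}^4$ has $(u,v)=z+|\omega|h$. Perturbing it shows that
$$z+h,\dots,z+4h\in S^\circ\ \Longrightarrow\ z\in S^\circ.$$
The set $S^\circ$ contains the preimage of a ball in some Lie quotient of $A^2$. Iterating with small $h$, it contains the preimage of the connected component of that ball. ∎

Put $T'=\iota^{-1}(A')$, and choose the cosets defining $Y$ so that every tetrahedron lies over $S$. The labels of $Y$ then range over a coset of $A'^6$. We apply Section 3.1 to this coset, by translation.

**Lemma 4.3.** *There is an admissible $R$ on this coset such that $\Box F=\Box R(\theta)$ almost everywhere on $Y$.*

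*Proof.* The function $\Box\Phi$ is invariant and $\mathcal D_2$-measurable. So $\Box F$ is a function $\Theta$ of the edge labels, unchanged by the action of vertex labels. It does not depend on the label joining $y_i$ to $y_i'$. Indeed, $\Box\Phi$ is a function not involving $y_i$ times one not involving $y_i'$, so the corresponding Fourier coefficients vanish.

For a further random tetrahedron $y''$,
$$\Theta(y,y')=\sum_\omega(-1)^{|\omega|}\Theta(y^\omega,y'').$$
Fix the labels within $y''$ generically. This writes $\Theta=\Box R'$, where $R'$ depends on $\theta$ and on an extra variable $\lambda_i$ at each vertex. The variable $\lambda_i$ records the labels joining that vertex to $y''$.

Now $\Box R'$ is the difference of a function not involving $\lambda_0'$ and one not involving $\lambda_0$, and it depends on neither variable. So neither function depends on them, and the identity persists with $\lambda_0'=\lambda_0$. Repeat this for the other colours, and fix the $\lambda_i$ generically, to obtain $R$.

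The invariance of $\Theta$ gives $\Box(dR)=0$. Fixing generic values for all primed variables expresses $dR$ as a sum of functions of the faces. ∎

*Proof of Proposition 4.1.* Restriction $\operatorname{Sym}^2\widehat A\to\operatorname{Sym}^2\widehat{A'}$ is onto. So there is a phase $\varphi$ with $q(R-R_\varphi)=0$ on $A'$. Apply Lemma 3.1(b) and (4.1), and replace $A'$ by $4A'$. We find a $\mathcal B$-measurable $h$ such that
$$F_1=F+\varphi\circ\operatorname{cr}-h$$
vanishes on almost every octahedron of $Y$. As $F_1$ depends only on the cross-ratio, it descends to $\bar Y$. By Lemma 3.4(a) it agrees almost everywhere with an invariant exact cochain, of some class $\mathfrak c$.

Let $L$ be given by Proposition 3.3 for this class, with level $m\in[0,2n)$. Put $n'=|T'|$ and $N=n/n'$. The class $\mathfrak c$ vanishes on $T'$, and $\alpha_0^2$ generates $H^3(T',\mathbb T)$. Hence $n'\mid m$.

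We next modify $C_L$ so that it also descends. Choose bounded integers $w^*_{ij}$ with $w_{ij}\equiv w^*_{ij}\pmod N$ on $Y$. If $n'$ is even, shrink $Y$ so that these congruences hold modulo $2N$. Put $r^*=u(w^*)$ and $s^*=v(w^*)$. For $r=r^*+Nr'$ and $s=s^*+Ns'$, define
$$h_1(r,s)=-\frac{m(rs^*-sr^*)}{2n^2}+\frac{mr's'}2 .$$
Adding $(nk,nl)$ to $(r,s)$ changes $L+h_1$ by
$$\frac m{2n'}(ks'-lr')+\frac{mkl}2+\frac{mn'}2(ks'+lr'+n'kl).$$
This is an integer when $n'$ is odd. It is also an integer when $n'$ is even, because $r'$ and $s'$ are then even.

So on $Y$ the cochain $C_L+h_1(u(w),v(w))$ equals $(L+h_1)(\operatorname{ind}\operatorname{cr},\operatorname{ind}(1-\operatorname{cr}))$, and descends to $\bar Y$. By (3.3), the term $h_1(u(w),v(w))$ is the coboundary of an invariant cochain. The descended cochain is therefore exact of class $\mathfrak c$.

Furthermore $h_1(\operatorname{ind}\operatorname{cr},\operatorname{ind}(1-\operatorname{cr}))$ is $\mathcal B$-measurable. To see this, approximate any real $\gamma$ by a multiple of $1/n$: this writes $e(\gamma\operatorname{ind}x)$ as a character times a piecewise continuous function of $\alpha_0(x)$. That covers both the linear term and the parities of $r',s'$.

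By Lemma 3.4(b), $F_1-L-h_1$ is a function of the labels on $Y$. Conditioning on the cross-ratio sends each character of the labels to zero or to an invariant character. So there is a phase $\varphi'$ such that $F-\varphi'\circ\operatorname{cr}$ is $\mathcal B$-measurable on some $S_0\in\mathcal B$ of positive measure.

It remains to pass from $S_0$ to $S$. Write $\eta\,e(-\delta\eta_{\varphi'})=\prod_j\zeta_j$, with one factor for each face. This product agrees on $S_0$ with a $\mathcal D_2$-measurable function. By A.1,
$$\prod_j|\mathbb E(\zeta_j\mid\mathcal D_2)|=1\quad\text{on }S_0.$$
By triple transitivity, $S_0$ has positive conditional measure over almost every face. Hence every $\zeta_j$ is $\mathcal D_2$-measurable. By Proposition 2.1(a), every section is $e(\varphi'\circ\operatorname{cr})$ times a $\mathcal B$-measurable function. Expanding the latter in characters proves the proposition, and with it Theorem 1.1. ∎

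## 5. Proofs of Theorems 1.2 and 1.3

By (4.1), $\delta(\eta_\varphi\circ g-\eta_\varphi)$ is $\mathcal D_2$-measurable for each $g\in\mathrm{PGL}_2$. Fixing one vertex shows that $e(\eta_\varphi)$ is a frame over $\mathcal D_2$.

A scalar frame $\zeta$ on $X^3$ is either $\mathcal D_2$-measurable or orthogonal to $\mathcal D_2$, because $\bar\zeta\,\mathbb E(\zeta\mid\mathcal D_2)$ is invariant. Consequently each $e(\varphi\circ\operatorname{cr})$ is either $\mathcal B$-measurable or orthogonal to $\mathcal B$.

**Lemma 5.1.** *Let $L$ be a dilogarithm of level zero and of standard odd prime order. Then $e(L)$ is orthogonal to $e(\varphi)$ for every phase $\varphi$ with no dilogarithmic term.*

*Proof.* Otherwise $L-\varphi$ is $\mathcal B$-measurable. By (4.1), $R_\varphi$ then has the same box derivative as a function of $(u,v)$, so $q(R_\varphi)=0$. That is,
$$2\sum_j\big((a_j\alpha_0)(b_j\alpha_0)-\alpha_0\cdot(a_jb_j\alpha_0)\big)=0\quad\text{in }\operatorname{Sym}^2\widehat A.$$
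Modulo $\mathcal B$-measurable functions, $Q_{a,b}$ is biadditive in $(a,b)$. It is also symmetric, by the identity $\lfloor x\rfloor y+x\lfloor y\rfloor\equiv xy-\{x\}\{y\}\pmod1$. Since $Q_{1,b}=0$, it follows that $2\varphi$ is $\mathcal B$-measurable.

Thus $2L=h(u,v)$ for a Borel function $h$ with $\delta h=0$ almost everywhere. Difference this equation in the pairs of labels $(\theta_{03},\theta_{12})$, $(\theta_{01},\theta_{23})$ and $(\theta_{02},\theta_{13})$. In each case only one face survives. So the second differences of $h$ vanish along both axes and along the diagonal.

Hence $h$ is an affine function plus a skew-symmetric biadditive form. The form factors through a finite cyclic quotient, so it is killed by $2$. The coefficients of $\theta_{01}$ and $\theta_{03}$, and the constant term, show that an affine solution is zero. Thus $4L=0$, and so $L=0$, almost everywhere. Equation (1.3) with a random fifth point gives $L=0$ everywhere, a contradiction. ∎

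*Proof of Theorem 1.2.* Let $[e_i:\tau]\in\{0,\pm1\}$ be the incidence number of a triple $\tau$ in $e_i$. By (3.2), $\psi_i\wedge(1-\psi_i)=\pm\sum_\tau[e_i:\tau]\mu_\tau$. The $\mu_\tau$ have disjoint supports and coefficients $\pm1$. So, modulo any prime, the wedges are independent exactly when the vectors $([e_i:\tau])_\tau$ are.

Suppose they are independent modulo every prime. Then the incidence matrix has an integer left inverse. By compactness, we must show for unbounded $p$ that $\Lambda_\Psi=0$ if some $f_j\circ\operatorname{cr}$ is orthogonal to $\mathcal B$. By the box norm bound, Proposition 4.1 and the dichotomy above, we may assume that $f_i=e(\varphi_i)$ for all $i$.

The integrand is then a $\mathcal D_2$-measurable function times
$$\prod_\tau e\Big(\sum_i[e_i:\tau]\,\eta_{\varphi_i}(x_\tau)\Big).$$
The factors are frames, and they are conditionally independent over $\mathcal D_2$. If the mean is nonzero, they are all $\mathcal D_2$-measurable. The left inverse shows that $\eta_{\varphi_j}$ is too. Then $\varphi_j\circ\operatorname{cr}$ is $\mathcal B$-measurable, a contradiction.

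Now let $(z_i)$ be a nontrivial relation modulo an odd prime $\ell$, and take $p\equiv-1\pmod\ell$. By A.4 there is a dilogarithm $L$ of level zero and order $\ell$. Coning from an extra point gives $\sum z_iL(\psi_i)=0$ whenever the $x_a$ are distinct. So $f_i=e(z_iL)$ gives $\Lambda_\Psi=1-o(1)$. If $z_i\neq0$, Lemma 5.1 shows that $f_i$ has correlation $o(1)$ with all products $\chi(x)\chi'(1-x)$. ∎

*Proof of Theorem 1.3.* Let $\zeta\in\mathbb F_{p^2}$ be a primitive fifth root of unity, and let $\chi$ be a character of $\mathbb F_{p^2}^\times$ of order $5$. Each $x\in\mathbb F_p$ has a unique fifth root in $\mathbb F_p$. Put
$$D_\zeta(y)=\prod_{j=1}^4(1-\zeta^jy)^j,\qquad e(L(x))=\chi\big(D_\zeta(x^{1/5})\big),\qquad E_p=\{x\neq0,1:L(x)=\tfrac15\}.$$
By A.5, the alternating sum of $L$ on (1.1) is zero. On a configuration in $E_p$ it would be $\frac15$, so there is no such configuration. Away from $0$ and $1$, the function $f$ is a linear combination of $e(jL)$ for $1\le j\le4$.

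For (1), the symmetries in A.5 allow us to assume that $x_0=\gamma^{-1}(1)\notin\{0,\infty\}$. For $\omega\in\{0,1\}^k$, let $\gamma_\omega(x)$ be $\gamma(x+\omega\cdot h)$ or $\gamma(xh^\omega)$, according to the norm considered. For all but a proportion $O_k(1/p)$ of the $h$, we have $\gamma_\omega(x_0)\notin\{0,1,\infty\}$ whenever $\omega\ne0$.

For such $h$, the inner sum in the Gowers norm is, up to $O_k(1)$, the sum of $\chi(P)$ over the $\mathbb F_p$-points of the curve $y_\omega^5=\gamma_\omega(x)$. Here $P=\prod_\omega D_\zeta(y_\omega)^{(-1)^{|\omega|}j}$. Geometrically this is a Kummer sum of order $5$ for $\bar P/P$, where the bar conjugates coefficients.

Every geometric component has a point over $x_0$ with $y_0=\zeta^{-1}$. The function $\bar P/P$ has order $3j$ there, so it is not a fifth power. By Weil's bound the sum is $O_k(\sqrt p)$. This proves (1). In particular $L\ne0$ for large $p$, and (2) follows from Lemma 5.1. ∎

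## Appendix A. Results from ergodic theory and cohomology

**A.1. Loeb spaces** [ES]. Fubini's theorem holds, and bounded measurable functions have internal lifts. If $F$ is $\mathcal A_S$-measurable, then $\mathbb E(F\mid\bigvee_j\mathcal A_{S_j})=\mathbb E(F\mid\bigvee_j\mathcal A_{S\cap S_j})$. In particular the $\mathcal A_S$ with $|S|=k$ are conditionally independent over $\mathcal D_{k-1}$. A bounded function on $X^k$ has zero box norm if and only if it is orthogonal to $\mathcal D_{k-1}$.

**A.2. Furstenberg–Zimmer theory** ([Fu]; see [EHK, Ja] for arbitrary groups and spaces). Let $\mathcal A,\mathcal A'\supset\mathcal D$ be $\sigma$-algebras preserved by a measure-preserving group action. Suppose that they are conditionally independent over $\mathcal D$, and that the action on $\mathcal A$ is ergodic. Then every invariant function in $L^2(\mathcal A\vee\mathcal A')$ is measurable for $\mathcal A'$ and countably many bounded $\mathcal A$-measurable finite-dimensional vectors $w$. These satisfy $\mathbb E(ww^*\mid\mathcal D)=I$ and $w\circ g=\rho_gw$, with $\rho_g$ unitary and $\mathcal D$-measurable.

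**A.3. Measurable cohomology** [Mo, AM]. For compact metrisable groups, Borel and almost-everywhere cochains give the same cohomology, and Shapiro's lemma holds. In positive degrees, cohomology with coefficients in $\mathbb T$ turns inverse limits into direct limits, and for Lie groups $H^k(A,\mathbb T)=H^{k+1}(BA,\mathbb Z)$. So if $A$ is abelian with cyclic finite quotients, then $H^2(A,\mathbb T)=0$ and $H^3(A,\mathbb T)=\operatorname{Sym}^2\widehat A$. With a suitable choice of sign, $\alpha\beta$ is represented by the cocycle $\beta\cup\gamma$ of Lemma 3.1.

**A.4. Finite fields** [Hu]. For large $p$, the pre-Bloch group of $\mathbb F_p$ has order $p+1$. Its characters are the dilogarithms of level zero. The group $H^3(G,\mathbb T)=H^4(G,\mathbb Z)$ is cyclic of order $p^2-1$.

The second Chern class of the Brauer lift of $\mathbb F_p^2$ is a generator, since on each Sylow subgroup of order prime to $p$ that lift acts freely on $S^3$. Consequently $\mathrm{GL}_2$ acts trivially on $H^3(G,\mathbb T)$, and restriction to $T$ is onto. The complex of tuples of distinct points of $X$ is acyclic in degrees at most $3$ [Fa].

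**A.5. The cyclic quantum dilogarithm** [CGZ, §§1–2]. For $p\equiv-1\pmod5$, the map $x\mapsto D_\zeta(x^{1/5})$, taken modulo fifth powers in $\mathbb F_{p^2}^\times$, satisfies the five-term relation on (1.1). This rests on an identity of Kashaev, Mangazeev and Stroganov. The substitutions $x\mapsto1/x$ and $x\mapsto1-x$ invert this map, up to a constant.
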